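\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbb{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\He}{\operatorname{He}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\title{\textbf{The Exact Distribution-Free $L^p$ Rate of Gaussian Coupling for Multivariate Empirical Distribution Functions}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine how closely the empirical process of $n$ independent observations in $d$ dimensions can be coupled with its Gaussian limit when nothing is assumed about their law. For every $d$ and every $2\leq p<\infty$, the optimal worst-case error in $L^p$ has exact order $n^{-1/2}(\log n)^{d-1/2}$. The lower bound holds in probability, for one fixed law and all large $n$. It is caused by skewness that accumulates over logarithmically many scales. A single coupling attains the upper bound for all $p$. Its uniform error is $O(n^{-1/2}(\log n)^d)$, which extends the bounds of Koml\'os--Major--Tusn\'ady and of Tusn\'ady to all laws and dimensions and is optimal up to a factor $\sqrt{\log n}$.
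\end{abstract}

\section{Introduction}
Goodness-of-fit tests and confidence bands for a distribution function are usually calibrated by a Gaussian process. A coupling of the empirical process with that Gaussian process bounds the error of this substitution for all Lipschitz statistics at once. Since the sampling law is unknown, the useful bounds are those that hold for every law. On the line, Koml\'os, Major and Tusn\'ady (1975) obtain the optimal distribution-free uniform error, $n^{-1/2}\log n$.

The corresponding rate in higher dimensions is a long-standing question. Tusn\'ady (1977) obtains $n^{-1/2}(\log n)^2$ for the uniform law on the square. For $d\geq3$, work beginning with Cs\"org\H{o} and R\'ev\'esz (1975) reaches $n^{-1/(2d)}$ up to logarithms (Massart, 1989; Rio, 1994; Koltchinskii, 1994); see Cattaneo and Yu (2025) for recent extensions. Philipp and Pinzur (1980) and Borisov (1982) treat arbitrary laws, also with a polynomial loss relative to $n^{-1/2}$. Beck (1985) gives lower bounds for the uniform law. We know of no published matching distribution-free bounds for any $d\geq2$, in either the uniform norm or an $L^p$ norm.

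Two other lines of work are closely related. Wasserstein bounds for sums of random vectors are developed by Zhai (2018), Eldan, Mikulincer and Zhai (2020), and Bonis (2020). Zhai replaces summands one at a time in the presence of a large Gaussian term, and Zhilova (2020, 2026) uses a fixed Gaussian component in Berry--Esseen comparisons. In discrepancy theory, Matou\v{s}ek, Nikolov and Talwar (2020) study boxes through Hilbert-space factorizations. Nikolov (2017) saves a logarithm by treating one coordinate as time and applying the signed series theorem of Banaszczyk (2012). We use Zhai's replacement scheme and Nikolov's treatment of the first coordinate.

We prove that the optimal distribution-free error in $L^p$, $2\leq p<\infty$, has order $n^{-1/2}(\log n)^{d-1/2}$. For the lower bound, we construct a law whose atoms have polynomially decreasing masses. The skewness of each dyadic block of atoms forces an error of order $n^{-1/2}(\log n)^{d-1}$, and different blocks force errors in orthogonal directions. For the upper bound, a Sobolev-type inequality supplies an analogue of the Haar subspaces for an arbitrary law. We then build the Gaussian process in logarithmically many stages whose errors add as if they were independent. In the uniform norm, our results place the optimal power of $\log n$ between $d-1/2$ and $d$; we do not determine it exactly.

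Section~\ref{sec:method} constructs the coupling, Section~\ref{sec:theory} states the upper and lower bounds, and Section~\ref{sec:discussion} discusses their scope. All proofs are in the Appendix.

\section{Methodology}\label{sec:method}
\subsection{Setup and Notation}
Let $X_1,\ldots,X_n$ be independent with law $P$ and distribution function $F$ on $\R^d$. With inequalities read coordinatewise, put
\[
 \alpha_n(x)=n^{-1/2}\sum_{i=1}^n\{\1(X_i\leq x)-F(x)\}.
\]
Let $B_P$ be the right-continuous centered Gaussian process with covariance $F(x\wedge y)-F(x)F(y)$. A \emph{coupling} is a construction of the sample and $B_P$ on one probability space.

Write $L=\log(en)$ and $Pf=\int f\,dP$. For a random variable, $\|\zeta\|_p=(\E|\zeta|^p)^{1/p}$. The norm $\|\cdot\|_{L^p}$ refers to Lebesgue measure on $[0,1]^d$, and $\|\cdot\|_{L^\infty}$ is the supremum. We use $|\cdot|$ for Euclidean norms and for the norm of $L^2(P)$, and $|f|_\infty$ for the supremum on the support of $P$. Constants $c,C>0$ are absolute unless they carry subscripts, and their values may change.

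\subsection{Target Rate}
The optimal distribution-free coupling error is
\[
 \mathcal R_{n,p}=\sup_P\ \inf_{\text{couplings}}\ \E\|\alpha_n-B_P\|_{L^p},
\]
where $P$ ranges over all probability laws on $[0,1]^d$. The cube serves only to define the norm. Our upper bounds hold for all laws on $\R^d$.

\subsection{Nested Subspaces}
After discretization, $P$ will have finite support. Let $\cH$ be the space of mean-zero functions in $L^2(P)$. An observation $X$ defines a random element $Z\in\cH$ by $\langle Z,f\rangle=f(X)$. It has mean zero and identity covariance. The empirical process corresponds to $S=\sum_{i=1}^nZ_i$, and its Gaussian counterpart to $N(0,nI)$.

\begin{assumption}[Nested subspaces]\label{ass:chain}
The law $P$ has finite support, and $\{0\}=E_0\subseteq E_1\subseteq\cdots$ are subspaces of $\cH$ such that $|g|_\infty^2\leq2^m|g|^2$ for all $g\in E_m$.
\end{assumption}
Let $\Pi_m$ be the orthogonal projection onto $E_m$. The assumption says that $|\Pi_mZ|^2\leq2^m$, and taking expectations gives $\dim E_m\leq2^m$. For $f\in\cH$ define
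\[
 [f]=\sup_{m\geq0}\max\{2^{m/2}|f-\Pi_mf|,\ |f-\Pi_mf|_\infty\}.
\]

\begin{proposition}[Subspaces for ordered classes]\label{prop:chain}
Let $P$ have support $\{1,\ldots,N\}$, and let $v_1,\ldots,v_N$ be vectors of norm at most one in a Euclidean space. There are subspaces satisfying Assumption~\ref{ass:chain} such that the functions $f_{k,u}(i)=\1(i\leq k)\langle u,v_i\rangle$ obey
\[
 [f_{k,u}-Pf_{k,u}]\leq C|u|\qquad\text{for all }k\text{ and }u.
\]
\end{proposition}
The constant does not depend on $N$, on $P$, or on the dimension of the vectors. On a grid with about $n$ points per axis, orthant indicators have this form with $|u|\leq C_dL^{d-1}$.

\subsection{Replacement of Summands}
Call a random element of $\cH$ \emph{admissible} if it has the law of $\xi Z+sG$. Here $\xi\in[0,2]$, $Z$ and $G\sim N(0,I)$ are independent, $s$ is a constant, and $\E\xi^2+s^2\leq1$. Such an element is centered, has covariance $(\E\xi^2+s^2)I$, and has third moment tensor $\E\xi^3\,\E Z^{\otimes3}$.

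\begin{lemma}[Replacement]\label{lem:replace}
Suppose Assumption~\ref{ass:chain} holds. Let $a\geq1$ and $r\leq20a$. For $i\leq r$, let $Y_i$ and $Y_i'$ be admissible with equal covariances. Consider the two sums of independent terms
\[
 V=\sqrt a\,G+\sum_{i=1}^rY_i,\qquad V'=\sqrt a\,G'+\sum_{i=1}^rY_i',\qquad G,G'\sim N(0,I).
\]
Their laws have a coupling such that, for all $f\in\cH$ and $p\geq2$,
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $\|\langle V-V',f\rangle\|_p\leq C[f]\{p+\sqrt{p\log(ea)}\}$;
\item $\|\langle V-V',f\rangle\|_p\leq C[f]\,p$, if each pair $Y_i,Y_i'$ also has equal third moments.
\end{enumerate}
\end{lemma}

\subsection{Construction of the Coupling}\label{sec:construction}
Lemma~\ref{lem:replace} needs a Gaussian term comparable to the whole sum. We grow this term geometrically using part (ii), and use the more costly part (i) only once. Let $\xi_0$ equal $2$ with probability $1/8$ and $0$ otherwise. Then $\E\xi_0^2=1/2$ and $\E\xi_0^3=1$, so $Z$ and $\xi_0Z+2^{-1/2}G$ have the same first three moments. Such multipliers are familiar from the wild bootstrap (Mammen, 1993; Zhilova, 2020).

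Let $K\geq0$ be the largest integer with $1+10(2^K-1)\leq n$, so that $n<20\cdot2^K$. Write $S=Z_1+S_0+\cdots+S_{K-1}+S_{\rm rest}$, where $S_j$ sums a block of $10\cdot2^j$ observations. Every draw below uses fresh randomness.
\begin{enumerate}[leftmargin=*]
\item Draw $G_0\sim N(0,I)$ independently of the sample.
\item For $j=0,\ldots,K-1$:
\begin{enumerate}[label=(\alph*)]
\item Lemma~\ref{lem:replace}(ii), with $a=2^j$, couples $G_j+S_j$ with $U_j+R_j$. Here $U_j\sim N(0,6\cdot2^jI)$, and $R_j$ is an independent sum of $10\cdot2^j$ independent copies of $\xi_0Z$. Draw $(U_j,R_j)$ from its conditional law given $G_j+S_j$.
\item Let $G_{j+1}$ be $U_j/3$ plus an independent $N(0,2^{j+2}I/3)$ vector, and put $A_j=U_j-G_{j+1}$. Then $G_{j+1}\sim N(0,2^{j+1}I)$ and $A_j\sim N(0,2^{j+2}I)$ are independent.
\end{enumerate}
\item Lemma~\ref{lem:replace}(i), with $a=2^K$, couples $V_*=G_K+\sum_jR_j+S_{\rm rest}$ with a centered Gaussian vector $U_*$ of the same covariance. Draw $U_*$ from its conditional law given $V_*$.
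\item Return $W=U_*+\sum_jA_j$.
\end{enumerate}
Step 2(b) passes only part of $U_j$ to the next stage. This makes the errors of different stages weakly dependent.

\section{Asymptotic Theory}\label{sec:theory}
\subsection{A General Coupling Bound}
\begin{theorem}[Coupling along nested subspaces]\label{thm:general}
Under Assumption~\ref{ass:chain}, the vector $W$ of Section~\ref{sec:construction} has law $N(0,nI)$, and
\[
 \|\langle S-W,f\rangle\|_p\leq C[f](\sqrt{pL}+p)\qquad(f\in\cH,\ p\geq2).
\]
\end{theorem}
Unlike the Haar expansions of Koltchinskii (1994) and Rio (1994), the subspaces need not come from partitions of the sample space.

\subsection{Upper Bounds for Distribution Functions}
\begin{theorem}[Distribution-free coupling]\label{thm:upper}
For every $d,n\geq1$ and every law $P$ on $\R^d$, there is a coupling such that
\begin{equation}\label{eq:pointwise}
 \sup_{x\in\R^d}\|\alpha_n(x)-B_P(x)\|_p\leq C_d\,n^{-1/2}L^{d-1}(\sqrt{pL}+p)\qquad(p\geq2)
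\end{equation}
and
\begin{equation}\label{eq:uniform}
 \Pr\Big\{\sup_{x\in\R^d}|\alpha_n(x)-B_P(x)|>C_d\,n^{-1/2}L^{d-1}(L+z)\Big\}\leq e^{-z}\qquad(z\geq0).
\end{equation}
\end{theorem}
For $d=1$, \eqref{eq:uniform} is the Koml\'os--Major--Tusn\'ady inequality. For $d=2$, it gives Tusn\'ady's bound for every law.

\subsection{A Least Favorable Law}
For vectors $\omega$ of $d$ positive integers, the functions $\psi_\omega(x)=\prod_{j=1}^d\sqrt2\sin(\pi\omega_jx_j)$ are orthonormal in $L^2[0,1]^d$. List them in order of increasing $\omega_1\cdots\omega_d$. Put $\Lambda=\lceil768\cdot2^{3(d+2)/2}\rceil$ and cut the list into consecutive groups of sizes $\Lambda2^k$, $k\geq0$. Let $\cV_k$ be the span of group $k$, and let $I_k=\{2^k,\ldots,2^{k+1}-1\}$.

\begin{proposition}[Skewness at every scale]\label{prop:law}
There are points $x_1,x_2,\ldots\in[0,1]^d$ for which the law
\[
 P_*=\sum_{k\geq0}\sum_{i\in I_k}\tfrac12\,4^{-k}\,\delta_{x_i}
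\]
has the following property. For all sufficiently large $k$, with $N=2^k$, there are functions $f_i\in\cV_k$, $i\in I_k$, such that:
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item they are orthogonal in $L^2[0,1]^d$, $\|f_i\|_{L^2}^2\leq1/N$, and $\sum_{i\in I_k}f_i(x)^2\leq1$ for all $x$;
\item their covariance matrix $\Sigma_k$ under $P_*$ satisfies $\tr\Sigma_k\leq1/N$ and $\|\Sigma_k\|_{\HS}^2\leq CN^{-3}$;
\item $\sum_{i\in I_k}P_*(f_i-P_*f_i)^3\geq c_d/N$.
\end{enumerate}
\end{proposition}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $P=P_*$. For all $n\geq n_0(d)$, every coupling, and every $\varepsilon>0$,
\[
 \Pr\{\|\alpha_n-B_P\|_{L^2}\leq\varepsilon\,n^{-1/2}L^{d-1/2}\}\leq C_d(\varepsilon^2+Ln^{-1/8}).
\]
\end{theorem}
Skewness is a known obstruction to coupling a single real sum (Rio, 2011). We combine this obstruction across blocks by the orthogonal-function method of Roth (1954).

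\subsection{The Optimal Rate}
\begin{corollary}[Exact order]\label{cor:rate}
For every $d\geq1$, every $2\leq p<\infty$, and all sufficiently large $n$,
\[
 c_d\,\frac{(\log n)^{d-1/2}}{\sqrt n}\leq\mathcal R_{n,p}\leq C_{d,p}\,\frac{(\log n)^{d-1/2}}{\sqrt n}.
\]
In the uniform norm, $c_d(\log n)^{d-1/2}\leq\sqrt n\,\mathcal R_{n,\infty}\leq C_d(\log n)^d$.
\end{corollary}
In particular, the univariate rate $n^{-1/2}\log n$ fails for a fixed law in the plane. The bivariate rate $n^{-1/2}(\log n)^2$ fails for a fixed law in every dimension $d\geq3$.

\section{Discussion}\label{sec:discussion}
In the worst case, each added dimension costs exactly one factor of $\log n$ in the $L^p$ coupling error. Both bounds reflect the same structure: there are about $\log n$ scales, each contributes $n^{-1/2}(\log n)^{d-1}$, and the contributions add in squares.

For $d\geq2$, a factor $\sqrt{\log n}$ separates our bounds in the uniform norm. The least favorable law is discrete, so our lower bound does not exclude better rates for laws with regular densities. The constants depend on $d$, and we have not tried to control their growth.

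\section*{References}
\begingroup\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}
Ambrosio, L., Gigli, N. and Savar\'e, G. (2008). \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}, 2nd ed. Birkh\"auser.

Banaszczyk, W. (2012). On series of signed vectors and their rearrangements. \emph{Random Structures Algorithms} 40, 301--316.

Beck, J. (1985). Lower bounds on the approximation of the multivariate empirical process. \emph{Z. Wahrsch. Verw. Gebiete} 70, 289--306.

Bonis, T. (2020). Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields} 178, 827--860.

Borisov, I. S. (1982). An approximation of empirical fields. In \emph{Nonparametric Statistical Inference}, Colloq. Math. Soc. J\'anos Bolyai 32, 77--87.

Boucheron, S., Lugosi, G. and Massart, P. (2013). \emph{Concentration Inequalities}. Oxford University Press.

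Cattaneo, M. D. and Yu, R. R. (2025). Strong approximations for empirical processes indexed by Lipschitz functions. \emph{Ann. Statist.} 53.

Cs\"org\H{o}, M. and R\'ev\'esz, P. (1975). A new method to prove Strassen type laws of invariance principle. II. \emph{Z. Wahrsch. Verw. Gebiete} 31, 261--269.

Dacorogna, B. and Moser, J. (1990). On a partial differential equation involving the Jacobian determinant. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7, 1--26.

Eldan, R., Mikulincer, D. and Zhai, A. (2020). The CLT in high dimensions: quantitative bounds via martingale embedding. \emph{Ann. Probab.} 48, 2494--2524.

Koltchinskii, V. (1994). Komlos--Major--Tusnady approximation for the general empirical process and Haar expansions of classes of functions. \emph{J. Theoret. Probab.} 7, 73--118.

Koml\'os, J., Major, P. and Tusn\'ady, G. (1975). An approximation of partial sums of independent RV's, and the sample DF. I. \emph{Z. Wahrsch. Verw. Gebiete} 32, 111--131.

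Mammen, E. (1993). Bootstrap and wild bootstrap for high dimensional linear models. \emph{Ann. Statist.} 21, 255--285.

Massart, P. (1989). Strong approximation for multivariate empirical and related processes, via KMT constructions. \emph{Ann. Probab.} 17, 266--291.

Matou\v{s}ek, J., Nikolov, A. and Talwar, K. (2020). Factorization norms and hereditary discrepancy. \emph{Int. Math. Res. Not.} 2020, 751--780.

M\"uller, S. and Schaback, R. (2009). A Newton basis for kernel spaces. \emph{J. Approx. Theory} 161, 645--655.

Nelson, E. (1973). The free Markoff field. \emph{J. Funct. Anal.} 12, 211--227.

Nikolov, A. (2017). Tighter bounds for the discrepancy of boxes and polytopes. \emph{Mathematika} 63, 1091--1113.

Peyre, R. (2018). Comparison between $W_2$ distance and $\dot H^{-1}$ norm, and localization of Wasserstein distance. \emph{ESAIM Control Optim. Calc. Var.} 24, 1489--1501.

Philipp, W. and Pinzur, L. (1980). Almost sure approximation theorems for the multivariate empirical process. \emph{Z. Wahrsch. Verw. Gebiete} 54, 1--13.

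Rio, E. (1994). Local invariance principles and their application to density estimation. \emph{Probab. Theory Related Fields} 98, 21--45.

Rio, E. (2011). Asymptotic constants for minimal distance in the central limit theorem. \emph{Electron. Commun. Probab.} 16, 96--103.

Roth, K. F. (1954). On irregularities of distribution. \emph{Mathematika} 1, 73--79.

Tusn\'ady, G. (1977). A remark on the approximation of the sample DF in the multidimensional case. \emph{Period. Math. Hungar.} 8, 53--55.

Zhai, A. (2018). A high-dimensional CLT in $W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields} 170, 821--845.

Zhilova, M. (2020). Nonclassical Berry--Esseen inequalities and accuracy of the bootstrap. \emph{Ann. Statist.} 48, 1922--1939.

Zhilova, M. (2026). Sharp and explicit Berry--Esseen inequalities over convex sets. arXiv:2611.13106.
\endgroup

\appendix
\section*{Appendix: Proofs}
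We use the following three facts.
\begin{enumerate}[label=(F\arabic*),leftmargin=*]
\item \textit{Superposition} (Ambrosio, Gigli and Savar\'e, 2008, Theorem 8.2.1). Let $(\mu_t)_{0\leq t\leq1}$ be a weakly continuous curve of probability laws on a Euclidean space. Suppose $\partial_t\mu_t+\operatorname{div}(b_t\mu_t)=0$ in the sense of distributions, with $\int_0^1\!\int|b_t|^2d\mu_t\,dt<\infty$. Then there is a random absolutely continuous path $\eta$ with $\eta_t\sim\mu_t$ for all $t$ and $\dot\eta_t=b_t(\eta_t)$ for almost all $t$.
\item \textit{Hypercontractivity} (Nelson, 1973). Let $G,G'$ be jointly Gaussian standard vectors with cross-covariance $\varrho I$. If $p\geq2$ and $\varrho^2\leq1/(p-1)$, then $\|\E\{g(G')\mid G\}\|_p\leq\|g(G')\|_2$. Hence a linear combination $\zeta$ of Hermite polynomials of degree $j$ in $G$ satisfies $\|\zeta\|_p\leq p^{j/2}\|\zeta\|_2$.
\item \textit{Sub-exponential moments.} If $\E e^{t\zeta}\leq e^{\sigma^2t^2}$ for $|t|\leq1/b$, then $\|\zeta\|_p\leq C(\sigma\sqrt p+bp)$ for $p\geq2$. Up to absolute factors in $\sigma$ and $b$, the hypothesis holds for: a sum of independent centered variables bounded by $b$ with total variance $\sigma^2$; a centered standard Gaussian quadratic form with symmetric matrix $\Theta$, where $\sigma=\|\Theta\|_{\HS}$ and $b=\|\Theta\|_{\op}$; and a centered variable with $\|\zeta\|_p\leq bp$ for all $p\geq2$, where $\sigma=b$.
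\end{enumerate}
For (F3), Dudley's entropy bound, Gaussian concentration, and the Efron--Stein and Gaussian Poincar\'e inequalities, see Boucheron, Lugosi and Massart (2013).

\subsection*{Nested subspaces}
\begin{proof}[Proof of Proposition~\ref{prop:chain}]
Replace $v_i$ by $(v_i,1)/\sqrt2$ and $u$ by $(\sqrt2u,0)$. This leaves $f_{k,u}$ unchanged, and the constant function $1$ now has the same form with a vector of norm $\sqrt2$. Let $P_i$ be the mass of $i$. For $g\in L^2(P)$ define
\[
 s_k(g)=\sum_{i\leq k}g(i)P_iv_i,\qquad (Tg)(i)=\tfrac12\langle v_i,s_{i-1}(g)+s_i(g)\rangle.
\]
Then $\langle f_{k,u},g\rangle=\langle u,s_k(g)\rangle$ and
\begin{equation}\label{eq:energy}
 |s_i(g)|^2-|s_{i-1}(g)|^2=2g(i)(Tg)(i)P_i.
\end{equation}
Summation and Cauchy--Schwarz give the Sobolev-type inequality
\begin{equation}\label{eq:sobolev}
 |Tg|_\infty^2\leq\max_k|s_k(g)|^2\leq2|g|\,|Tg|.
\end{equation}
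The adjoint $T^*$ is the same operator for the reversed order, so also $|T^*h|_\infty^2\leq2|h|\,|T^*h|$.

For $\lambda>0$, let $Q_\lambda$ project onto the eigenspaces of $T^*T$ with eigenvalues greater than $\lambda^2$. Any $g$ in its range equals $T^*h$ for some $h$ with $|h|\leq|g|/\lambda$. Any $g$ in its kernel has $|Tg|\leq\lambda|g|$, and hence $|\langle f_{k,u},g\rangle|\leq\sqrt{2\lambda}\,|u||g|$. Therefore
\begin{equation}\label{eq:two_bounds}
 |g|_\infty^2\leq2|g|^2/\lambda\quad(g\in\operatorname{range}Q_\lambda),\qquad
 |(I-Q_\lambda)f_{k,u}|^2\leq2\lambda|u|^2.
\end{equation}

We next show that
\begin{equation}\label{eq:sup_remainder}
 |(I-Q_\lambda)f_{k,u}|_\infty\leq6|u|.
\end{equation}
Fix $i$ and put $\chi=\1_{\{i\}}/P_i$, so that $\langle g,\chi\rangle=g(i)$. It suffices to show $|s_k\{(I-Q_\lambda)\chi\}|\leq6$. The first bound in \eqref{eq:two_bounds} gives $|Q_\lambda\chi|^2\leq2/\lambda$. Splitting the singular values dyadically gives
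\[
 |T(I-Q_\lambda)\chi|^2\leq\sum_{l\geq0}4^{-l}\lambda^2\,|Q_{\lambda/2^{l+1}}\chi|^2\leq8\lambda.
\]
The operator $T$ is triangular with nonnegative diagonal, so $\lambda g+Tg=\lambda\chi$ has a solution $g$, which vanishes before $i$. With $b=|v_i|^2/2$,
\[
 g(i)P_i=\frac{\lambda}{\lambda+bP_i}\leq1,\qquad
 (Tg)(i)^2P_i=\frac{b^2\lambda^2P_i}{(\lambda+bP_i)^2}\leq\frac\lambda8.
\]
Thus $|s_i(g)|\leq1$. For $j>i$ we have $g(j)=-(Tg)(j)/\lambda$, so by \eqref{eq:energy} the quantity $|s_j(g)|^2$ decreases at step $j$ by $2(Tg)(j)^2P_j/\lambda$. Consequently
\[
 \max_k|s_k(g)|\leq1,\qquad|Tg|^2\leq\lambda,\qquad|\chi-g|=|Tg|/\lambda\leq\lambda^{-1/2}.
\]
The function $h=g-(I-Q_\lambda)\chi=Q_\lambda\chi-(\chi-g)$ satisfies $|h|\leq(1+\sqrt2)\lambda^{-1/2}$ and $|Th|\leq(1+\sqrt8)\lambda^{1/2}$. By \eqref{eq:sobolev}, $|s_k(h)|\leq5$, which proves \eqref{eq:sup_remainder}.

It remains to center. Put $f=f_{k,u}-Pf_{k,u}$. For $m\leq3$ take $E_m=\{0\}$ and use $|f|_\infty\leq2|u|$. For $m\geq4$, put $Q=Q_\lambda$ with $\lambda=2^{1-m}$, and $E_m=\cH\cap\operatorname{range}Q$. Assumption~\ref{ass:chain} holds by \eqref{eq:two_bounds}. Applying \eqref{eq:two_bounds} and \eqref{eq:sup_remainder} to $f_{k,u}$ and to $1$ gives
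\[
 |f-Qf|\leq C2^{-m/2}|u|,\quad|f-Qf|_\infty\leq C|u|,\quad|1-Q1|^2\leq2^{3-m}\leq\tfrac12,\quad|Q1|_\infty\leq C.
\]
Finally, $\Pi_mf=Qf-\langle f,Q1\rangle Q1/|Q1|^2$. Here $|Q1|^2\geq1/2$ and, since $Pf=0$,
\[
 |\langle f,Q1\rangle|=|\langle f-Qf,1-Q1\rangle|\leq C2^{-m}|u|.
\]
Hence $[f]\leq C|u|$.
\end{proof}

\subsection*{Replacement of summands}
\begin{proof}[Proof of Lemma~\ref{lem:replace}]
Let $c_0\in(0,1)$ be a small absolute constant, chosen below. For $p\geq2$, let $m(p)$ be the largest integer $m\geq1$ with $2^m\leq c_0a/p$, or zero if there is none. Put $m_*=m(2)$ and $v_m=2^m/a$. We first couple the projections of $V$ and $V'$ onto $E=E_{m_*}$; this is trivial if $E=\{0\}$.

\medskip\noindent\textit{Step 1: a transport for one summand.}
Fix one pair $Y,Y'$ and put $y=a^{-1/2}\Pi_{m_*}Y$ and $y'=a^{-1/2}\Pi_{m_*}Y'$. Call $E_m\ominus E_{m-1}$ \emph{band} $m$. Use coordinates in an orthonormal basis $(e_k)$ of $E$ in which each vector lies in one band. Let $\gamma$ be the standard Gaussian law on $E$, with Hermite polynomials $\He_\beta$ normalized by $\int\He_\beta^2d\gamma=\beta!$.

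Write $Y=\xi Z+sG$. For $m\leq m_*$ we have $|\Pi_my|\leq a^{-1/2}(2^{1+m/2}+|\Pi_mG|)$. This bound does not involve $Z$, and its $2j$-th moment is at most $(Cjv_m)^j$ because $\dim E_m\leq2^m$. In particular, $\E e^{|y|^2}<\infty$ when $c_0$ is small. The convolution of $\gamma$ with the law of $y$ therefore has a square-integrable density with respect to $\gamma$,
\[
 \rho(w)=\E e^{\langle y,w\rangle-|y|^2/2}=\sum_\beta\frac{\E y^\beta}{\beta!}\He_\beta(w).
\]
Jensen's inequality gives $\rho\geq e^{-\E|y|^2/2}\geq1/2$. Define $\rho'$ from $y'$ in the same way, and put $t_\beta=\E y'^\beta-\E y^\beta$.

Let $|\beta|_m$ be the total degree of $\beta$ in band $m$, and let $1_k$ be the $k$-th unit multi-index. Define a vector field $J$ on $E$ by setting, for $e_k$ in band $m$,
\begin{equation}\label{eq:flux}
 \langle J,e_k\rangle=\sum_{\beta\text{ supported in bands }\leq m}\frac{t_{\beta+1_k}}{\beta!\,(1+|\beta|_m)}\He_\beta.
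\end{equation}
Let $J_j$ be its part of degree $j$. The first two moments agree, so $J_0=J_1=0$.

The coordinates of $y$ are uncorrelated with variance at most $1/a$. Bessel's inequality therefore gives $\|\E(U\otimes\Pi_my)\|_{\HS}^2\leq\E\|U\|_{\HS}^2/a$ for any random tensor $U$. For $g$ in band $m$ and $j\geq2$, it follows that
\[
 \big\|\E\{\langle y,g\rangle(\Pi_my)^{\otimes j}\}\big\|_{\HS}^2
 \leq a^{-1}\E\{\langle y,g\rangle^2|\Pi_my|^{2(j-1)}\}
 \leq Ca^{-2}|g|^2(Cjv_m)^{j-1}.
\]
The last step uses the bound on $|\Pi_my|$ above, with independence for the term $\xi g(X)$ and Cauchy--Schwarz for the term $s\langle G,g\rangle$. The same estimate holds for $y'$. By \eqref{eq:flux}, $\|\langle J_j,g\rangle\|_{L^2(\gamma)}^2$ is at most $1/j!$ times the squared Hilbert--Schmidt norm of the difference of the two tensors. Since $j^j\leq e^jj!$, there is an absolute constant $C_1$ such that
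\begin{equation}\label{eq:degree}
 \|\langle J_j,g\rangle\|_{L^2(\gamma)}\leq Ca^{-1}|g|(C_1v_m)^{(j-1)/2}.
\end{equation}
Require also that $C_1c_0\leq1/4$. Then $J\in L^2(\gamma)$.

The adjoint of $\partial_k$ in $L^2(\gamma)$ maps $\He_\beta$ to $\He_{\beta+1_k}$. Suppose $m$ is the highest band in which $\nu\neq0$ has positive degree. In $\sum_k\partial_k^*\langle J,e_k\rangle$, the polynomial $\He_\nu$ then has coefficient
\[
 \sum_{e_k\text{ in band }m}\frac{t_\nu\,\nu_k}{\nu!\,|\nu|_m}=\frac{t_\nu}{\nu!}.
\]
Thus $\int\varphi(\rho'-\rho)\,d\gamma=\int\langle\nabla\varphi,J\rangle\,d\gamma$ for smooth compactly supported $\varphi$.

As in Dacorogna and Moser (1990) and Peyre (2018), interpolate linearly: $\rho_t=(1-t)\rho+t\rho'\geq1/2$. The laws $\rho_t\gamma$ solve the continuity equation with velocity $J/\rho_t$. By (F1) and Minkowski's inequality, there is a pair $\eta_0\sim\rho\gamma$, $\eta_1\sim\rho'\gamma$ with
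\begin{equation}\label{eq:transport}
 \|\langle\eta_1-\eta_0,g\rangle\|_p\leq2\|\langle J,g\rangle\|_{L^p(\gamma)}\qquad(g\in E,\ p\geq2).
\end{equation}

\medskip\noindent\textit{Step 2: the size of the transport.}
Fix $p$ and $f$ with $[f]=1$. Put $f_m=(\Pi_m-\Pi_{m-1})f$, so that $|f_m|^2\leq2^{1-m}$, and put $g=\Pi_{m(p)}f$. By (F2) and \eqref{eq:degree},
\[
 \|\langle J_j,f_m\rangle\|_{L^p(\gamma)}\leq Ca^{-3/2}p\,(C_1pv_m)^{(j-2)/2}.
\]
For $1\leq m\leq m(p)$ we have $C_1pv_m\leq2^{m-m(p)}/4$. Summing geometric series in $j$ and $m$ gives
\begin{equation}\label{eq:high}
 \sum_{j\geq3}\|\langle J_j,g\rangle\|_{L^p(\gamma)}\leq Ca^{-3/2}p.
\end{equation}

If the third moments agree, $J_2=0$. In general, put $\kappa=\E\xi'^3-\E\xi^3$, so that $|\kappa|\leq8$. Then
\[
 \langle J_2,g\rangle=\tfrac12\kappa a^{-3/2}\sum_{k,l}\Theta_{kl}\{w_kw_l-\1(k=l)\},
\]
where $\Theta$ is symmetric and supported on the first $m(p)$ bands. If $e_k$ and $e_l$ lie in bands $i\leq i'\leq m(p)$, formula \eqref{eq:flux} gives
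\[
 \Theta_{kl}=P(h_{ii'}e_ke_l),\qquad h_{ii'}=\theta f_{i'}+\sum_{i'<m\leq m(p)}f_m,
\]
with $\theta=1/2$ if $i<i'$ and $\theta=1/3$ if $i=i'$. We have $|h_{ii'}|^2\leq|f-\Pi_{i'-1}f|^2\leq2^{1-i'}$. By Bessel's inequality in $l$ and Assumption~\ref{ass:chain}, block $(i,i')$ of $\Theta$ has squared Hilbert--Schmidt norm at most
\[
 \sum_{e_k\text{ in band }i}|h_{ii'}e_k|^2\leq2^i|h_{ii'}|^2\leq2^{1+i-i'}.
\]
Hence $\|\Theta\|_{\HS}^2\leq Cm_*$, and Schur's test applied to the block norms gives $\|\Theta\|_{\op}\leq C$. By (F3),
\begin{equation}\label{eq:quadratic}
 \|\langle J_2,g\rangle\|_{L^p(\gamma)}\leq Ca^{-3/2}(\sqrt{pm_*}+p).
\end{equation}

\medskip\noindent\textit{Step 3: all summands and the remaining bands.}
Replace $Y_i$ by $Y_i'$ for $i=1,\ldots,r$ in turn. At each replacement, couple the two projected sums by adding one independent copy of the other projected summands to both $\sqrt a\,\eta_0$ and $\sqrt a\,\eta_1$. Glue these $r$ couplings along their common marginals. Then draw $V$ and $V'$ from their conditional laws given their projections. This coupling depends on neither $f$ nor $p$.

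Since $r\sqrt a\leq20a^{3/2}$, the bounds \eqref{eq:transport}--\eqref{eq:quadratic} give $\|\langle V-V',g\rangle\|_p\leq C(p+\sqrt{pm_*})$. The square-root term is absent when the third moments agree. The remainder satisfies $|f-g|_\infty\leq1$ and, by maximality of $m(p)$, $|f-g|^2\leq2^{-m(p)}\leq2p/(c_0a)$. Applying (F3) to the bounded and Gaussian parts of each sum gives
\[
 \|\langle V,f-g\rangle\|_p+\|\langle V',f-g\rangle\|_p\leq C(\sqrt{pa}\,|f-g|+p|f-g|_\infty)\leq Cp.
\]
The lemma follows because $m_*\leq C\log(ea)$.
\end{proof}

\subsection*{The general coupling bound}
\begin{proof}[Proof of Theorem~\ref{thm:general}]
Stage $j$ uses only $G_j$, the new block $S_j$, and fresh randomness. Its outputs $A_j,R_j,G_{j+1}$ are mutually independent. By induction, $A_0,R_0,\ldots,A_j,R_j,G_{j+1}$ and the unused observations are mutually independent. Each application of Lemma~\ref{lem:replace} therefore has the required input law; the last one involves $n-1\leq20\cdot2^K$ summands. Moreover, $U_*$ is independent of $(A_j)_{j<K}$. Thus $W$ is centered Gaussian, and its covariance is the identity times
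\[
 4(2^K-1)+2^K+5(2^K-1)+\{n-1-10(2^K-1)\}=n.
\]
With $\Delta_j=G_j+S_j-U_j-R_j$, telescoping gives
\[
 S-W=(Z_1-G_0)+\sum_{j<K}\Delta_j+(V_*-U_*).
\]
Let $[f]=1$. The first term contributes at most $C\sqrt p$ to $\|\langle S-W,f\rangle\|_p$, since $|f|_\infty\leq1$. The last contributes at most $C(p+\sqrt{pL})$, by Lemma~\ref{lem:replace}(i).

For the middle term, note that $\Omega_j=(G_j,S_j,U_j,R_j)$ is a Markov chain whose transition passes through $U_j$ and then $G_{j+1}$. After standardization, these two Gaussian vectors have cross-covariance $3^{-1/2}I$. By (F2) and conditional Jensen,
\[
 \|\E\{g(\Omega_{j+1})\mid\Omega_j\}\|_4\leq\|g(\Omega_{j+1})\|_2.
\]
For nonnegative functions $h_j$ of $\Omega_j$, put $g_{K-1}=h_{K-1}$ and $g_j=h_j\E(g_{j+1}\mid\Omega_j)$. H\"older's inequality gives $\|g_j\|_2\leq\|h_j\|_4\|g_{j+1}\|_2$, and so
\[
 \E\prod_{j<K}h_j=\E g_0\leq\prod_{j<K}\|h_j\|_4.
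\]
Each $\langle\Delta_j,f\rangle$ is centered, and its $p$-norm is at most $Cp$ for all $p\geq2$ by Lemma~\ref{lem:replace}(ii). Taking $h_j=\exp(t\langle\Delta_j,f\rangle)$ and using (F3), we obtain
\[
 \E\exp\Big(t\sum_{j<K}\langle\Delta_j,f\rangle\Big)\leq e^{CKt^2}\qquad(|t|\leq c).
\]
By (F3) again, the middle term contributes at most $C(\sqrt{pK}+p)$, and $K\leq CL$.
\end{proof}

\subsection*{Upper bounds for distribution functions}
\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $F_1,\ldots,F_d$ be the marginal distribution functions. By Sklar's theorem, $P$ is the image of a law with uniform marginals under the coordinatewise quantile maps. Both processes for $P$ are the corresponding processes for that law evaluated at $(F_j(x_j))_{j\leq d}$. We may therefore assume that $P$ has uniform marginals.

Choose $n_*=2^\ell\in[n,2n)$ and divide $(0,1]^d$ into half-open cells with upper corners $a/n_*$, $a\in\{1,\ldots,n_*\}^d$. Put $M=(\ell+1)^{d-1}$. Each $a'=(a_2,\ldots,a_d)$ belongs to exactly $M$ products $D$ of dyadic intervals of $\{1,\ldots,n_*\}$. Each set $\{a':a'\leq b'\}$ is a disjoint union of a family $\mathcal D_b$ of at most $M$ such products. Define
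\[
 v_a=M^{-1/2}\{\1(a'\in D)\}_D,\qquad u_b=M^{1/2}\{\1(D\in\mathcal D_b)\}_D,
\]
with $v_a=u_b=1$ if $d=1$. Then $|v_a|=1$, $|u_b|\leq M$, and $\1(a\leq b)=\1(a_1\leq b_1)\langle u_b,v_a\rangle$.

Order the cells of positive mass by $a_1$, breaking ties arbitrarily. Proposition~\ref{prop:chain} and Theorem~\ref{thm:general} couple the two processes on the grid. Draw the sample and the whole path $B_P$ from their conditional laws given the respective grid values. The error $\mathcal E=\sqrt n(\alpha_n-B_P)$ satisfies
\[
 \|\mathcal E(b/n_*)\|_p\leq CM(\sqrt{pL}+p).
\]

Consider a closed cell. The oscillation of $\sqrt n\alpha_n$ on it is at most $d$ plus the numbers of observations in $d$ slabs of probability $1/n_*$. Each count has exponential moment at most $e^{e-1}$, so this oscillation has $p$-norm at most $C_dp$. Also $\E\{B_P(x)-B_P(x')\}^2\leq\sum_j|x_j-x_j'|$. Dudley's bound and Gaussian concentration show that the oscillation of $\sqrt nB_P$ has $p$-norm at most $C_d\sqrt p$. Hence
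\[
 \Big\|\sup_{x\in\text{cell}}|\mathcal E(x)|\Big\|_p\leq C_dL^{d-1}(\sqrt{pL}+p),
\]
which proves \eqref{eq:pointwise}. The supremum over a cell exceeds $e$ times this bound with probability at most $e^{-p}$. A union bound over the $n_*^d$ cells, with $p=d\log n_*+z+2$, proves \eqref{eq:uniform}.
\end{proof}

\subsection*{The least favorable law}
\begin{proof}[Proof of Proposition~\ref{prop:law}]
Put $b=2^{-d}$, $D_k=\dim\cV_k=\Lambda2^k$, and $w_i=4^{-k}/2$ for $i\in I_k$. Thus $\sum_{i\in I_k}w_i=2^{-k-1}$ and $\sum_{i\geq2^k}w_i=2^{-k}$. In this proof, $\cV_k$ carries the Lebesgue inner product. Define $\Psi_k(x)\in\cV_k$ by $\langle\Psi_k(x),g\rangle=(b/D_k)^{1/2}g(x)$. Since $\psi_\omega^2\leq1/b$,
\begin{equation}\label{eq:features}
 \|\Psi_k(x)\|_{L^2}\leq1,\qquad\int\Psi_k(x)\otimes\Psi_k(x)\,dx=\frac b{D_k}I.
\end{equation}

We choose the points recursively and use the associated Newton basis (M\"uller and Schaback, 2009). For $i\in I_k$, write the component of $\Psi_k(x_i)$ orthogonal to $\Psi_k(x_1),\ldots,\Psi_k(x_{i-1})$ as $s_ie_i$, with $s_i\geq0$ and $e_i$ a unit vector. Put $f_i(x)=\langle e_i,\Psi_k(x)\rangle$. Given the earlier points, choose $x_j$, where $j\in I_l$, so that
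\begin{align}
 s_j^2&\geq b/4,\label{eq:choose1}\\
 \sum_{i\in I_k,\ i<j}f_i(x_j)^2&\leq32(l-k+1)^2/\Lambda&&(0\leq k\leq l),\label{eq:choose2}\\
 \sum_{2^k\leq i<j}w_i\langle\Psi_k(x_i),\Psi_k(x_j)\rangle^2&\leq32(l-k+1)^24^{-k}/\Lambda&&(0\leq k\leq l).\label{eq:choose3}
\end{align}
To see that this is possible, draw $x_j$ uniformly. The orthogonal complement defining $s_j$ has dimension at least $D_l-2^{l+1}\geq D_l/2$. By \eqref{eq:features}, $s_j^2\leq1$ and $\E s_j^2\geq b/2$, so \eqref{eq:choose1} has probability at least $b/4$. The left sides of \eqref{eq:choose2} and \eqref{eq:choose3} have means at most $b/\Lambda$ and $b4^{-k}/\Lambda$. By Markov's inequality, the probability that any of these conditions fails is at most $(b/16)\sum_{r\geq1}r^{-2}<b/4$.

Fix $k$ and put $N=2^k$. The vectors $e_i$, $i\in I_k$, are orthonormal, and $f_i=(b/D_k)^{1/2}e_i$. Together with \eqref{eq:features}, this proves (i). By construction, $f_i(x_j)=0$ for $j<i$ and $f_i(x_i)=s_i$.

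Let $\Xi=\{P_*(f_if_{i'})\}_{i,i'\in I_k}$. It is the compression of $\sum_{j\geq N}w_j\Psi_k(x_j)\otimes\Psi_k(x_j)$ to the span of the $e_i$. Hence $\tr\Xi\leq1/N$, and \eqref{eq:choose3} gives
\[
 \|\Xi\|_{\HS}^2\leq\sum_{j\geq N}w_j^2+2\sum_{l\geq k}2^{-l-1}\,\frac{32(l-k+1)^24^{-k}}\Lambda\leq CN^{-3}.
\]
Since $0\preceq\Sigma_k\preceq\Xi$, this proves (ii).

We have $f_i^3\geq-f_i^2$ and $\sum_{r\geq0}(r+1)^22^{-r}=12$. Conditions \eqref{eq:choose1} and \eqref{eq:choose2} therefore give
\[
 \sum_{i\in I_k}P_*f_i^3\geq\sum_{i\in I_k}w_is_i^3-\sum_{j\geq N}w_j\sum_{i\in I_k,\ i<j}f_i(x_j)^2
 \geq\frac1{2N}\Big\{\Big(\frac b4\Big)^{3/2}-\frac{384}\Lambda\Big\}\geq\frac{(b/4)^{3/2}}{4N}.
\]
Centering changes the left side by at most
\[
 5\sum_{i\in I_k}(P_*f_i^2)^{3/2}\leq5(\tr\Xi)^{1/2}\|\Xi\|_{\HS}\leq CN^{-2}.
\]
This proves (iii) for large $k$.
\end{proof}

\subsection*{The lower bound and the optimal rate}
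\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Constants in this proof may depend on $d$. Write $\partial=(-1)^d\partial_1\cdots\partial_d$. A finite linear combination $g$ of the $\psi_\omega$ vanishes on the boundary of the cube, so
\begin{equation}\label{eq:parts}
 g(y)=\int_{[0,1]^d}\1(y\leq x)\,\partial g(x)\,dx.
\end{equation}
The functions $\partial\psi_\omega$ are orthogonal, with norms $\pi^d\omega_1\cdots\omega_d$. At least $(t/2)(\log t/d)^{d-1}$ frequencies have product at most $t\geq1$; to see this, let $\omega_1,\ldots,\omega_{d-1}\leq t^{1/d}$ and count the choices of $\omega_d$. The $i$-th frequency in the list thus has product at most $Ci/\{\log(ei)\}^{d-1}$. Hence the spaces $\partial\cV_k$ are mutually orthogonal, and
\begin{equation}\label{eq:derivative}
 \|\partial g\|_{L^2}\leq C\,\frac{2^k}{(k+1)^{d-1}}\,\|g\|_{L^2}\qquad(g\in\cV_k).
\end{equation}

\medskip\noindent\textit{Step 1: a cubic statistic separates the processes at each scale.}
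Let $\mathcal K=\{k:n^{9/20}\leq2^k\leq n^{1/2}\}$. Both the size of $\mathcal K$ and its elements have order $L$. Fix $k\in\mathcal K$, and put $N=N_k=2^k$ and $\mu=\mu_k=n/N^2\in[1,n^{1/10}]$. For $i\in I_k$ define
\[
 \zeta_i=\sqrt n\int\alpha_n\,\partial f_i\,dx,\qquad\zeta_i'=\sqrt n\int B_P\,\partial f_i\,dx.
\]
By \eqref{eq:parts}, $\zeta=(\zeta_i)_{i\in I_k}$ is a sum of $n$ independent copies of $Y=\{f_i(X)-Pf_i\}_{i\in I_k}$, and $|Y|\leq2$. The vector $\zeta'$ is centered Gaussian with the same covariance $\Gamma=n\Sigma_k$. Proposition~\ref{prop:law}(ii) gives
\[
 \tr\Gamma\leq N\mu,\qquad\|\Gamma\|_{\op}\leq\|\Gamma\|_{\HS}\leq C\mu\sqrt N.
\]
Since $\E\zeta_i^4\leq3\Gamma_{ii}^2+4\Gamma_{ii}$ and $\E\zeta_i'^4=3\Gamma_{ii}^2$,
\begin{equation}\label{eq:fourth}
 \sum_{i\in I_k}\E(\zeta_i^4+\zeta_i'^4)\leq CN\mu^2.
\end{equation}

Let $\Phi_k(z)=\sum_{i\in I_k}z_i^3$. Proposition~\ref{prop:law}(iii) gives $\E\Phi_k(\zeta)\geq c_1N\mu$ for some $c_1>0$, whereas $\E\Phi_k(\zeta')=0$. Let $\widetilde\zeta$ be a sum of $n-1$ independent copies of $Y$, independent of $Y$. It obeys the same fourth moment bound, so $\E\max_i\widetilde\zeta_i^{\,2}\leq C\mu\sqrt N$. By the Efron--Stein inequality,
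\begin{align*}
 \Var\Phi_k(\zeta)&\leq n\E\Big(3\sum_i\widetilde\zeta_i^{\,2}Y_i+3\sum_i\widetilde\zeta_iY_i^2+\sum_iY_i^3\Big)^2\\
 &\leq C\|\Gamma\|_{\op}\sum_i\E\widetilde\zeta_i^{\,4}+C\tr\Gamma\,\big(\E\max_i\widetilde\zeta_i^{\,2}+1\big)\leq CN^{3/2}\mu^3.
\end{align*}
The Gaussian Poincar\'e inequality gives $\Var\Phi_k(\zeta')\leq9\|\Gamma\|_{\op}\sum_i\E\zeta_i'^4\leq CN^{3/2}\mu^3$. Apply Chebyshev's inequality to each statistic separately. Under any coupling,
\begin{equation}\label{eq:separation}
 \Pr\{\Phi_k(\zeta)-\Phi_k(\zeta')<c_1N\mu/2\}\leq C\mu/\sqrt N\leq Cn^{-1/8}.
\end{equation}

\medskip\noindent\textit{Step 2: combining the scales.}
Put $q_i=\zeta_i^2+\zeta_i\zeta_i'+\zeta_i'^2$, so that $\zeta_i^3-\zeta_i'^3=(\zeta_i-\zeta_i')q_i$. Define the random function
\[
 g=\sum_{k\in\mathcal K}\frac1{N_k\mu_k}\sum_{i\in I_k}q_if_i.
\]
By \eqref{eq:separation}, outside an event of probability at most $CLn^{-1/8}$,
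\begin{equation}\label{eq:duality}
 cL\leq\sum_{k\in\mathcal K}\frac{\Phi_k(\zeta)-\Phi_k(\zeta')}{N_k\mu_k}
 =\sqrt n\int(\alpha_n-B_P)\,\partial g\,dx
 \leq\sqrt n\,\|\alpha_n-B_P\|_{L^2}\|\partial g\|_{L^2}.
\end{equation}
Whatever the coupling, \eqref{eq:fourth} gives $\sum_{i\in I_k}\E q_i^2\leq CN_k\mu_k^2$. Orthogonality of the spaces $\partial\cV_k$, the bound \eqref{eq:derivative}, and Proposition~\ref{prop:law}(i) then give
\[
 \E\|\partial g\|_{L^2}^2\leq C\sum_{k\in\mathcal K}\frac{N_k^2}{L^{2d-2}}\cdot\frac1{N_k}\cdot\frac{N_k\mu_k^2}{(N_k\mu_k)^2}\leq CL^{3-2d}.
\]
If \eqref{eq:duality} holds and $\sqrt n\|\alpha_n-B_P\|_{L^2}\leq\varepsilon L^{d-1/2}$, then $\|\partial g\|_{L^2}^2\geq c^2L^{3-2d}/\varepsilon^2$. By Markov's inequality, this has probability at most $C\varepsilon^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
For finite $p$, the upper bound follows from \eqref{eq:pointwise} by Jensen's inequality and Fubini's theorem. For $p=\infty$, integrate \eqref{eq:uniform} over $z$. For the lower bounds, choose $\varepsilon$ in Theorem~\ref{thm:lower} with $C_d\varepsilon^2=1/4$. For large $n$, every coupling for $P_*$ then has $L^2$ error greater than $\varepsilon n^{-1/2}L^{d-1/2}$ with probability at least $1/2$. Finally, $\|\cdot\|_{L^p}\geq\|\cdot\|_{L^2}$ for $2\leq p\leq\infty$.
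\end{proof}

\end{document}
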